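# Fourier series converge almost everywhere beyond $L\log L$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Fourier series of every function in $L\log L/(\log\log L)^{1/250}$ converges almost everywhere. Thus $L\log L$ is not the optimal Orlicz class. We also prove that $S_mf=o(\log m/(\log\log m)^c)$ almost everywhere for every $f\in L^1$ and $c<1/30$. This disproves Hardy's conjecture that his 1913 bound $o(\log m)$ is sharp. Improved $L^p$ and weighted bounds for the Carleson operator follow.

## 1. Introduction

Let $S_mf$ be the partial Fourier sums of $f$ on $\mathbb T=\mathbb R/\mathbb Z$, and let $S^*f=\sup_m|S_mf|$. Let $\mathcal C$ be the Carleson operator on $\mathbb R$.

### Previous results

*Convergence.* Almost everywhere convergence was proved in $L^2$ by Carleson [C], in $L^p$ by Hunt [Hu], in $L\log L\log\log L$ by Sjölin [Sj], and in $L\log L\log\log\log L$ by Antonov [A]. The long-conjectured case of $L\log L$ is announced in the 2026 preprint [O]. Konyagin [K] constructed divergent series in $\varphi(L)$ whenever $\varphi(u)=o(u\sqrt{\log u/\log\log u})$; see also the recent preprint [X]. I have not had access to the texts of [O] and [X], and neither is used below.

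*Growth.* Hardy [H] proved that $S_mf=o(\log m)$ a.e. for $f\in L^1$, and conjectured that this is sharp. Zygmund asked whether the sufficient condition $\sum_m\omega(f,1/m)_1/m<\infty$ for a.e. convergence can be weakened, where $\omega(f,\cdot)_1$ is the $L^1$ modulus of continuity. Masyutin [M] records both questions as open in November 2026.

*Norms.* Di Plinio and Lerner [DL] deduced weighted bounds for $\mathcal C$ from its weak-$L^p$ norms. They considered it likely that $\|\mathcal C\|_{L^p}\lesssim(p')^2$ is sharp as $p\to1$. Di Plinio and Fragkos [DF] later proved the weak-$L^p$ bound $O(p')$.

### New results

**Theorem 1.** If
$$\int_{\mathbb T}\frac{|f|\log(e+|f|)}{(\log\log(e^e+|f|))^{1/250}}<\infty,$$
then $S_mf\to f$ almost everywhere.

**Theorem 2.** If $f\in L^1(\mathbb T)$ and $c<1/30$, then $S_mf(x)=o\big(\log m/(\log\log m)^c\big)$ for almost every $x$.

Put $\Psi(r)=r(\log(e+r))^{-1/240}$.

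**Theorem 3.** If $r\ge1$, $\|f\|_1\le1$ and $\|f\|_\infty\le e^r$, then $\|S^*f\|_{1,\infty}\le C\Psi(r)$.

**Corollary 4.**

(a) For $1<p\le2$, $\|\mathcal C\|_{L^p\to L^{p,\infty}}\le C\Psi(p')$ and $\|\mathcal C\|_{L^p}\le Cp'\Psi(p')$. In particular, $\|\mathcal C\|_{L^p}=o((p')^2)$ as $p\to1$.

(b) For $1<p<\infty$,
$$\|\mathcal C\|_{L^p(w)}\le C_p[w]_{A_p}^{\max(p',\,2/(p-1))}\big(\log(e+[w]_{A_p})\big)^{-1/240}.$$

(c) If $\sum_{m\ge3}\omega(f,1/m)_1\,m^{-1}(\log\log m)^{-1/240}<\infty$, then $S_mf\to f$ a.e.

The exponents are not optimized, and I do not determine the optimal class.

### The main estimate

Write $e(t)=e^{2\pi it}$ and $\hat\nu(\xi)=\int e(\xi y)\,d\nu(y)$. Let $\nu_Y$ be the normalized restriction of $\nu$ to $Y$.

**Theorem 5.** Let $n\ge2$. Let $\mathcal P_0=\{I_0\},\mathcal P_1,\dots,\mathcal P_n$ be successively finer finite partitions of a dyadic interval $I_0\subset[0,1)$ into dyadic intervals. Let $I_t(x)\in\mathcal P_t$ contain $x$. Let $\mu$ be a probability measure on $I_0$ with density at most $e^n/|I_0|$. Suppose that
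$$A^{-1}|Q|/|I_0|\le\mu(Q)\le A|Q|/|I_0| \tag{1.1}$$
for every dyadic $Q\subset I_0$ containing a member of $\mathcal P_n$. Then
$$\int\sup_{\xi\in\mathbb Z}\sum_{t<n}\big|\hat\mu_{I_{t+1}(x)}(\xi)-\hat\mu_{I_t(x)}(\xi)\big|\,d\mu(x)\le\frac{C_An}{(\log n)^{1/30}}. \tag{1.2}$$

The trivial bound is $2n$. To improve it, we refine the partitions using about $n/L$ extra bits. On each resulting cell, the kernel $e(\xi y)$ restricted to the large Fourier coefficients has factorization norm at most $e^L$. Comparing many values of $L$ shows that its entropy is usually much smaller than $L$. This lets us build a random frequency that nearly hides the choice of $\xi$ and reveals little about $x$. The existence of such a random frequency rules out oscillation.

Sections 2–5 prove Theorem 5, and Sections 6–8 deduce the other results.

*Sources of ideas.* Section 3 uses the slow growth of iterated sums, as in [KV] and the work on approximate duality [BLR]. Section 6 is related to the entropic proof of Chang's lemma [IMR]. I recall that [O] also uses entropy, so that section may overlap with it. Section 7 follows the scheme of Carleson and Hunt. Section 8 uses Petermichl's averaging [P] and Stein's random translations [St].

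*Conventions.* Constants may depend on $A$, and null sets are ignored. $H$ and $D$ denote Shannon entropy and relative entropy. $\lambda_I$ is normalized Lebesgue measure on $I$. A *random frequency* is an integer-valued random variable with finite range. In a sum of random frequencies the terms are independent.

## 2. Factorization norm and entropy

Let $u$ be a kernel on $X\times Y$, with one of the two sets finite. Let $\gamma(u)$ be the infimum of $\sup_x\|\alpha_x\|\sup_y\|\beta_y\|$ over Hilbert space representations $u(x,y)=\langle\alpha_x,\beta_y\rangle$.

This is a norm, and it is submultiplicative under pointwise products. It does not increase when rows or columns are deleted, repeated, or multiplied by scalars of modulus at most one. It dominates the trace norm of $u$ as an operator between $L^2$ spaces of probability measures.

For finite $\Xi\subset\mathbb Z$, let $\gamma(\Xi,Y)$ be the norm of $e(\xi y)$ on $\Xi\times Y$. It is subadditive under unions of frequency sets and submultiplicative under their sums. The exponential series gives
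$$\gamma(\Xi,Y)\le\exp(2\pi\operatorname{diam}\Xi\cdot\operatorname{diam}Y).\tag{2.1}$$

**Lemma 6.** Let $W,B$ be compact subsets of one of the groups $\mathbb T,\mathbb Z$, with Haar measure $|W|>0$. Let $X$ be a subset of the other group. For a measurable kernel $u$ on $X\times W$, put
$$\kappa(x)=|W|^{-1}\int_We(xw)\overline{u(x,w)}\,dw.$$
Then the kernel $\kappa(x)e(xb)$ on $X\times B$ has norm at most $\gamma(u)(|W+B|/|W|)^{1/2}$.

*Proof.* Write $\overline{u(x,w)}=\langle\alpha_x,\beta_w\rangle$. The kernel is the inner product of $v\mapsto e(xv)\alpha_x$ and $v\mapsto1_W(v-b)\beta_{v-b}$ in $L^2(W+B,dv/|W|)$. ∎

Let $X$ be a random frequency with law $P$, and let $\nu$ be a probability measure on $\mathbb T$. Put
$$\psi_y=\big(\sqrt{P(z)}\,e(zy)\big)_z,\qquad\sigma_\nu=\int\psi_y\psi_y^*\,d\nu(y),\qquad\rho(X;\nu)=-\operatorname{tr}\sigma_\nu\log\sigma_\nu .$$
Equivalently, $\rho=\sum s_j^2\log s_j^{-2}$, where the $s_j$ are the singular values of $e(zy)$ between $L^2(\nu)$ and $L^2(P)$. So the two variables play symmetric roles.

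We use standard properties of von Neumann entropy [W, Ch. 5]: concavity, subadditivity, monotonicity of relative entropy under channels, and Pinsker's inequality $D(\sigma\|\tau)\ge\frac12\|\sigma-\tau\|_1^2$. We need the following consequences.

**(E1)** $\rho$ is concave and translation invariant in each of $P$ and $\nu$. Moreover,
$$\rho(X;\nu)\le\rho(X+X';\nu)\le\rho(X;\nu)+\rho(X';\nu),\qquad\rho(X;\nu*\nu')\le\rho(X;\nu)+\rho(X;\nu').$$
The lower bound follows from concavity. The upper bounds follow from subadditivity and symmetry, since $\psi^X_y\otimes\psi_y^{X'}$ and $\psi_y^{X+X'}$ have the same Gram kernel.

**(E2)** If $X$ takes values in $\Xi$ and $\nu(Y)=1$, Jensen's inequality gives $\rho(X;\nu)\le2\log\sum s_j\le2\log\gamma(\Xi,Y)$.

**(E3)** If $\nu$ has density at most $K$, then $H(X)\le\rho(X;\nu)+\log K$. Indeed, $\sigma_\nu\le K\operatorname{diag}P$, its diagonal is $P$, and the logarithm is operator monotone.

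**(E4)** For a mixture $\nu=\sum p_\alpha\nu_\alpha$, define the Holevo quantity
$$\chi(X)=\rho(X;\nu)-\sum p_\alpha\rho(X;\nu_\alpha)=\sum p_\alpha D(\sigma_{\nu_\alpha}\|\sigma_\nu).$$
Let $\zeta$ be a function of $X$, and let $X_\zeta$ be $X$ conditioned on $\zeta$. Then $\chi(X)\ge\mathbb E\chi(X_\zeta)$, because passing to block diagonal parts is a channel.

For a dyadic interval $I$, put
$$h_I(X)=H(\lfloor|I|X\rfloor),\qquad N_I(\Xi)=\#\{\lfloor|I|\xi\rfloor:\xi\in\Xi\}.$$
Neither increases as $I$ shrinks. Let $U_I$ be uniform on $\{0,\dots,|I|^{-1}-1\}$. Comparing the blocks of length $|I|^{-1}$ containing $X$ and $X+U_I$ gives
$$\big|H(X+U_I)+\log|I|-h_I(X)\big|\le\log2.\tag{2.2}$$
If $\nu$ lives on an arc of length at most $2|I|$, then $\rho(U_I;\nu)\le C$ by (2.1) and (E2). If also $\nu$ has density at most $K/|I|$, then (E1), (E3) and (2.2) give
$$h_I(X)\le\rho(X;\nu)+\log K+C.\tag{2.3}$$

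## 3. A rectangle of small norm

Through Section 5 we may assume that $n$ is large. Fix
$$\epsilon=(\log n)^{-1/30},\qquad\ell=n^{0.95}.$$

**Lemma 7.** Let $\nu$ be a probability measure on an interval $I\subset\mathbb T$ with density at most $e^{2n}/|I|$. Suppose $|\hat\nu|\ge\epsilon$ on a nonempty finite set $\Xi\subset\mathbb Z$. Then there are $\Xi'\subset\Xi$ and a compact set $Y$ such that
$$|\Xi'|\ge e^{-\ell}|\Xi|,\qquad\nu(Y)\ge\epsilon^2/3,\qquad\gamma(\Xi',Y)\le e^\ell.$$

*Proof.* Put $q=\lfloor n^{1/16}\rfloor$ and $e_a(y)=e(ay)$. Inner products are taken in $L^2(\nu)$ or its tensor powers.

**Step 1: regularization.** Choose a nonempty $\Xi_1\subset\Xi$ and a unit vector $g$ maximizing $c|\Xi_1|^{q^{-15}}$, where $c=\min_{a\in\Xi_1}|\langle e_a,g\rangle|$. Comparison with $(\Xi,1)$ gives $c\ge\epsilon$ and $|\Xi_1|\ge\epsilon^{q^{15}}|\Xi|$.

Multiply each $e_a$, $a\in\Xi_1$, by a phase so that its inner product with $g$ is positive. Let $g_0$ be the point of least norm in the convex hull of these vectors. Then $\|g_0\|\ge\langle g_0,g\rangle\ge c$, and $|\langle e_a,g_0\rangle|\ge\|g_0\|^2$ on $\Xi_1$. Maximality forces $g_0=cg$. Hence $|g|\le1/\epsilon$.

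Put $\tau=\epsilon^2/(48q^8)$. By maximality, every unit vector $g'$ satisfies
$$\#\{a\in\Xi_1:|\langle e_a,g'\rangle|\ge(1+\tau)c\}\le(1+\tau)^{-q^{15}}|\Xi_1|\le e^{-3q^6}|\Xi_1|.\tag{3.1}$$
We claim that for $1\le k\le q^4$ and $G\in L^2(\nu^k)$,
$$\#\{a\in\Xi_1:|\langle e_a^{\otimes k},G\rangle|>2c^k\|G\|\}\le e^{-q^6}|\Xi_1|.\tag{3.2}$$

Suppose not. By (3.1), at least half of this set satisfies $|\langle e_a,g\rangle|\le(1+\tau)c$. Call that part $\Xi_2$. By Cauchy–Schwarz, the mean of $|\langle e_a,e_{a'}\rangle|^k$ over $\Xi_2^2$ is at least $4c^{2k}$. So for some $a'\in\Xi_2$, a proportion at least $c^{2k}$ of the $a\in\Xi_2$ satisfy
$$|\langle e_a,e_{a'}\rangle|\ge3^{1/k}c^2\ge(1+1/k)c^2.$$
Let $v$ be the component of $e_{a'}$ orthogonal to $g$. These $a$ satisfy $|\langle e_a,v\rangle|\ge c^2/(2k)$. After multiplying $v$ by a phase, the arguments of $\langle e_a,v\rangle$ and $\langle e_a,g\rangle$ differ by at most $\pi/3$ for a third of them. For those $a$, with $s=c/(4k)$,
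$$\frac{|\langle e_a,g+sv\rangle|}{\|g+sv\|}\ge c\sqrt{1+s^2}\ge(1+\tau)c.$$
Their number is at least $\frac16e^{-q^6}\epsilon^{2q^4}|\Xi_1|$, contradicting (3.1). This proves (3.2).

**Step 2: an approximate factorization.** Let $\nu'=|g|^2\nu$, and let $p_k$ be the density of $\nu'^{*k}$. Then $p_1\le e^{3n}/|I|$, and $p_k$ lives on a set of measure at most $k|I|$. The differential entropies of $p_1,\dots,p_{q^4+1}$ therefore increase by at most $4n$ in total. So for some $k\le q^4$,
$$\mathbb E\log\frac{p_k(w)}{p_{k+1}(w+y)}\le\frac{4n}{q^4},$$
where $w\sim p_k$ and $y\sim\nu'$ are independent. The negative part of the logarithm has mean at most one, since the reciprocal ratio has mean at most one.

Put $b=10^5n/q^2$ and $E_y=\{w:p_k(w)\le e^bp_{k+1}(w+y)\}$. Two applications of Markov's inequality give a compact $Y\subset I$ with $\nu'(Y)\ge1/3$ and
$$\int_{E_y^c}p_k\le10^{-4}q^{-2}\qquad(y\in Y).$$
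In particular, $\nu(Y)\ge\epsilon^2/3$. Let $\phi$ be the density of $(\bar g\nu)^{*k}$, and define on $\Xi_1\times Y$
$$u(a,y)=\langle e_a,g\rangle^{-k}\int_{E_y}e(a(w+y))\phi(w)\,dw.$$
Then $|u|\le\epsilon^{-k}$. Without the restriction to $E_y$, this expression equals $e(ay)$. Apply (3.2) to $G=g^{\otimes k}1_{E_y^c}(y_1+\dots+y_k)$, which has norm at most $1/(100q)$. For each $y\in Y$ we get
$$|u(a,y)-e(ay)|\le\frac1{50q}\quad\text{for all but a proportion }e^{-q^6}\text{ of the }a\in\Xi_1.\tag{3.3}$$

By Cauchy–Schwarz, $|\phi|^2$ is at most $p_k$ times the density of $\nu^{*k}$. Hence $\int_{E_y}|\phi(w)|^2/p_{k+1}(w+y)\,dw\le e^b$. Factoring through $L^2(p_{k+1})$ in the variable $w+y$ gives
$$\gamma(u)\le\epsilon^{-k}e^{b/2}.$$

**Step 3: an exact factorization.** Let $jY$ be the $j$-fold sumset. We have $|Y|\ge e^{-3n}|I|/3$ and $|jY|\le j|I|$. So for some $1\le j\le q$, the set $W=jY$ satisfies $|W+Y|\le e^{4n/q}|W|$.

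Choose Borel representations $w=y_1(w)+\dots+y_j(w)$ with $y_i(w)\in Y$, and put $u'(a,w)=\prod_iu(a,y_i(w))$. Then $\gamma(u')\le e^{Cn/q}$. By (3.3), the mean of $|u'(a,w)-e(aw)|$ over $\Xi_1\times W$ is at most
$$e^{1/50}-1+qe^{-q^6}(1+\epsilon^{-q^5})\le1/4.$$
So the function $\kappa$ of Lemma 6, formed with $u'$, satisfies $|\kappa|\ge1/2$ on a set $\Xi'$ containing at least half of $\Xi_1$. Dividing by $\kappa$ gives $\gamma(\Xi',Y)\le e^{Cn/q}\le e^\ell$. Finally, $\epsilon^{q^{15}}/2\ge e^{-\ell}$. ∎

## 4. An entropy criterion for small oscillation

**Lemma 8.** Let $\nu$ be a probability measure on a dyadic interval $I$. Let $\mathcal G_0,\dots,\mathcal G_T$ be successively finer finite measurable partitions, with $\mathcal G_0$ trivial and atoms $G_t(x)$. Let $Z$ be a random frequency, and let $\chi$ be its Holevo quantity for the mixture $\nu=\sum_{G\in\mathcal G_T}\nu(G)\nu_G$.

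Let $\Xi$ be finite and $u\ge0$. Suppose that $h_I(Z+X)-h_I(Z)\le u$ for every $X$ with values in $\Xi$. Then
$$\int\max_{a\in\Xi}\frac1T\sum_{t<T}|\hat\nu_{G_{t+1}(x)}(a)-\hat\nu_{G_t(x)}(a)|\,d\nu(x)\le C\Big(\frac{u+\chi+1}T\Big)^{1/6}.$$

*Proof.* We may assume that $\zeta=(u+\chi+1)/T\le1$. Let $x\sim\nu$, and let $a(x)$ be a $\mathcal G_T$-measurable maximizer. Let $z$ be independent of $x$, with the law $P$ of $Z+U_I$. Put $w=a(x)+z$.

By (2.2), the mutual information of $\mathcal G_T$ and $w$ is $H(w)-H(z)\le u+C$. By (E1), the Holevo quantity of $z$ is at most $\chi+C$. Write $\sigma_G$ for the matrix formed from $P$ and $\nu_G$.

Cut $[0,T]$ into blocks $[s,s']$ of length $b=\lfloor\zeta^{-1/3}\rfloor$, the last possibly shorter. For one block, write $K=G_s(x)$ and $J=G_{s'}(x)$. Let $\alpha$ be the mutual information of $J$ and $w$ given $K$, and let $\beta=\mathbb ED(\sigma_J\|\sigma_K)$. Both quantities telescope, so the sum of $\alpha+\beta$ over the blocks is at most $C\zeta T$.

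For a fixed integer $w$, the vector $F_{J,w}=\int e(-wy)\psi_y\,d\nu_J(y)$ has entries $\sqrt{P(z)}\,\overline{\hat\nu_J(w-z)}$. With $E_J=|\sigma_J-\sigma_K|$, Cauchy–Schwarz gives
$$F_{J,w}F_{J,w}^*\le\sigma_J\le\sigma_K+E_J.$$
By duality, $F_{J,w}=\sigma_K^{1/2}v_{J,w}+E_J^{1/2}v'_{J,w}$ with $\|v_{J,w}\|,\|v'_{J,w}\|\le1$.

For an intermediate atom $G$, put $v_{G,w}=\sum_J\nu_G(J)v_{J,w}$. For fixed $w$ this is a martingale in the unit ball. Row $z$ of $\sigma_K^{1/2}$ has norm $\sqrt{P(z)}$. Hence there are unit vectors $\kappa_{K,z}$ with
$$\Big|\overline{\hat\nu_G(w-z)}-\langle v_{G,w},\kappa_{K,z}\rangle\Big|\le\sum_J\nu_G(J)\sqrt{E_J(z,z)/P(z)}.$$
The right side does not involve $w$. Since $z$ and $x$ are independent, its mean is at most $(\mathbb E\operatorname{tr}E_J)^{1/2}\le(2\beta)^{1/4}$.

Now consider $b^{-1}\sum_{s\le t<s'}\|v_{G_{t+1},w}-v_{G_t,w}\|$. This is a function of $(J,w)$ bounded by $2$. If $J$ and $w$ were independent given $K$, its mean would be at most $b^{-1/2}$, by orthogonality of martingale differences. By Pinsker's inequality, its actual mean is at most $b^{-1/2}+C\sqrt\alpha$.

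Since $w-z=a(x)$, averaging over the blocks bounds the integral in the lemma by $C(b^{-1/2}+(b\zeta)^{1/4})\le C\zeta^{1/6}$. ∎

## 5. Proof of Theorem 5

Expectations refer to $x\sim\mu$. Put $\mathcal P_t=\mathcal P_n$ for $t>n$. All constructions below are likewise constant after time $n$.

A *cell* is a set $Y$ of positive $\mu$-measure, together with an interval $I=I(Y)\in\bigcup_t\mathcal P_t$ containing it. Define
$$d(Y)=\log\frac{\mu(I)}{\mu(Y)},\qquad\operatorname{Sp}(Y)=\{\xi\in\mathbb Z:|\hat\mu_Y(\xi)|\ge\epsilon\},$$
$$\Phi(Z,Y)=h_I(Z)-\rho(Z;\mu_Y).$$

**Lemma 9.** (a) $\Phi(Z,Y)\le n+d(Y)+C$.

(b) If finitely many cells $Y_\alpha$ partition $Y$, and $I(Y_\alpha)\subset I=I(Y)$, then
$$\Phi(Z,Y)\le\sum_\alpha\mu_Y(Y_\alpha)\Phi(Z,Y_\alpha)+d(Y)+\log(1+h_I(Z))+C.$$

*Proof.* Part (a) follows from (2.3) and (1.1).

For (b), group the cells according to $k=\lfloor h_{I(Y_\alpha)}(Z)\rfloor$. This gives a mixture $\mu_Y=\sum p_k\nu_k$ with at most $1+h_I(Z)$ terms. Fix a group, let $s$ be the largest length of its intervals, and put $\zeta=\lfloor sZ\rfloor$. Then $H(\zeta)\le h_{I(Y_\alpha)}(Z)+1$ throughout the group.

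Each dyadic interval of length $s$ charged by $\nu_k$ contains some $I(Y_\alpha)$, so it satisfies (1.1). Hence $\nu_k*\lambda_{[0,s]}$ has density at most $Ce^{d(Y)}/(p_k|I|)$.

The conditioned variable $Z_\zeta$ has range of diameter at most $1/s$. So $\rho(Z_\zeta;\lambda_{[0,s]})\le C$, and $\rho(Z_\zeta;\mu_{Y_\alpha})\le C$ throughout the group. By (2.3) and (E1),
$$h_I(Z_\zeta)\le\rho(Z_\zeta;\nu_k)+d(Y)+\log(1/p_k)+C.$$
Average over $\zeta$ and use (E4):
$$h_I(Z)-H(\zeta)\le\rho(Z;\nu_k)-\sum_\alpha\nu_k(Y_\alpha)\rho(Z;\mu_{Y_\alpha})+d(Y)+\log(1/p_k)+C.$$
Now average over $k$ and use concavity of $\rho$. ∎

### Step 1: refining the partitions

Fix $L\in[n^{0.99},n]$. We construct partitions $\mathcal Y_t$ into cells with $I(Y)\in\mathcal P_t$. Each cell carries a finite set $\Omega\subset\mathbb Z$ and a count of *successes*. Start with $Y=I_0$, $\Omega=\{0\}$ and count zero. Call a cell *regular* if $d(Y)\le\ell$ and its count is less than $n^{0.02}$.

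At time $t$, intersect the existing cells with $\mathcal P_t$, keeping their data. Then repeat the following operation as long as possible. Take a regular cell $Y$ for which there are $Y'\subset Y$ and a finite set $\Xi'$ with
$$\mu_Y(Y')\ge\epsilon^2/3,\qquad\gamma(\Xi',Y')\le e^\ell,\qquad N_I(\Omega+\Xi')>e^LN_I(\Omega).$$
Split $Y$ into $Y'$ and $Y\setminus Y'$. On $Y'$, replace $\Omega$ by $\Omega+\Xi'$ and record a success.

Each piece either gains a success or loses a fixed proportion of its mass, so the procedure stops. The result is $\mathcal Y_t$. Let $Y_t(x)$ be its cell containing $x$. Let $\Sigma_t(x)$ be the number of splits that $x$ has undergone by time $t$. At every stage,
$$\log\gamma(\Omega,Y)\le2n^{0.97}.\tag{5.1}$$

**Counting the splits.** A success raises $\log N_I(\Omega)$ by more than $L$. Just after a success, let $Z$ be uniform on a set with one element of $\Omega$ from each occupied block of length $1/|I|$. Then $h_I(Z)=\log N_I(\Omega)$ and $d(Y)\le2\ell$. Also $\rho(Z;\mu_Y)\le4n^{0.97}$, by (5.1) and (E2). So Lemma 9(a) gives $\log N_I(\Omega)\le2n$.

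Apply Lemma 9(b) to the partition of this cell into the cells where the next success occurs and the final cells where none does. It shows that $\log N_I(\Omega)$ falls in the meantime by at most $Cn^{0.97}$ on average. By telescoping, the expected number of successes is at most $3n/L$. Each split is a success with conditional probability at least $\epsilon^2/3$, so
$$\mathbb E\Sigma_n\le9n/(\epsilon^2L).\tag{5.2}$$

Given $I_t(x)$, the outcomes of the splits form a binary prefix code for $Y_t(x)$. Hence, for $t\le t'$,
$$H(\mathcal Y_t|\mathcal P_t)\le\mathbb E\Sigma_t,\qquad H(\mathcal Y_{t'}|\mathcal P_{t'})\le H(\mathcal Y_t|\mathcal P_{t'})+\mathbb E(\Sigma_{t'}-\Sigma_t).\tag{5.3}$$
Since $\mathbb Ed(Y_t)=H(\mathcal Y_t|\mathcal P_t)$, Markov's inequality shows that $Y_t$ is irregular with probability $O(n^{-0.01})$.

**The spectrum of a regular cell.** We claim that every regular $Y\in\mathcal Y_t$ satisfies
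$$N_I(\operatorname{Sp}(Y))\le e^{3n},\qquad\gamma(\operatorname{Sp}(Y),Y)\le e^L.\tag{5.4}$$
The density of $\mu_Y$ is at most $e^{2n}/|I|$, and $|\hat\mu_Y|$ is $2\pi|I|$-Lipschitz on $\mathbb R$. Plancherel's theorem gives the first bound.

Choose one element of $\operatorname{Sp}(Y)$ from each occupied block. Repeated use of Lemma 7 covers these elements by at most $4ne^\ell$ sets $\Xi'$. Since $Y$ was not split, each satisfies $N_I(\Omega+\Xi')\le e^LN_I(\Omega)$.

Apply Lemma 6 with $W=\Omega+\{0,\dots,|I|^{-1}-1\}$, $B=\Xi'$ and $u(y,w)=e(wy)$. It gives $\gamma(\Xi',Y)\le C\gamma(\Omega,Y)e^{L/2}$. Sum over the sets $\Xi'$, and use (2.1) to fill in the blocks. By (5.1), the result is $\exp(L/2+O(n^{0.97}))\le e^L$. This proves (5.4).

### Step 2: comparing values of $L$

Put $\delta=\epsilon^{28}$ and $i_*=\lceil\epsilon^{-29}\rceil$. Carry out Step 1 separately for each of
$$L_i=n^{0.99}(\log n)^i\le n,\qquad0\le i\le i_*,$$
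obtaining partitions $\mathcal Y^i_t$.

Fix $t$. Let $G_i$ be the union of the rectangles $\operatorname{Sp}(Y)\times Y$ over regular $Y\in\mathcal Y_t^i$, and put $G_{<i}=\bigcup_{i'<i}G_{i'}$. For $i\ge1$ and regular $Y\in\mathcal Y^i_t$, define
$$\operatorname{Sp}^*(Y)=\big\{a\in\operatorname{Sp}(Y):\mu_Y\{y:(a,y)\notin G_{<i}\}\le\delta\big\}.$$
The sets $G_i\setminus G_{<i}$ are disjoint. Therefore, for every integer $a$ and every $I\in\mathcal P_t$,
$$\sum_{i=1}^{i_*}\ \sum_{Y\in\mathcal Y_t^i\text{ regular}}\mu_I(Y)\,1_{\operatorname{Sp}(Y)\setminus\operatorname{Sp}^*(Y)}(a)\le\frac1\delta.\tag{5.5}$$

We claim that
$$\rho(X;\mu_Y)\le C\delta L_i\quad\text{whenever $X$ takes values in }\operatorname{Sp}^*(Y).\tag{5.6}$$

The regular cells of levels below $i$ cut $I(Y)$ into at most $(e^\ell+1)^i$ atoms. On each atom, (5.4) bounds the norm of $e(ay)1_{G_{<i}}(a,y)$ by $ie^{L_{i-1}}$. So this kernel has norm at most $e^{2L_{i-1}}$ on $\operatorname{Sp}^*(Y)\times Y$. The remainder of $e(ay)$ has Hilbert–Schmidt norm at most $\sqrt\delta$ with respect to $\mu_Y$ and the law of $X$.

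Let $s_j$ be the singular values of the full kernel. Let $m$ be the sum of $s_j^2$ over $s_j<e^{-3L_{i-1}}$. Pair the two pieces above with this part of the singular value decomposition. We get $m\le e^{-L_{i-1}}+\sqrt{\delta m}$, so $m\le4\delta$. Since $\sum s_j\le e^{L_i}$, Jensen's inequality gives
$$\rho(X;\mu_Y)\le6L_{i-1}+2m\log(e^{L_i}/m)\le C\delta L_i.$$

### Step 3: constructing the random frequency

Fix $i\ge1$ and drop it from the notation. Put $\eta=\epsilon^{16}$ and $T=\lfloor\epsilon^4L\rfloor$.

We attach a random frequency $Z_Y$ to each $Y\in\mathcal Y_t$. It is inherited from time $t-1$, starting from zero. If $Y$ is regular, replace $Z_Y$ by $Z_Y+X$ as long as some $X$ with values in $\operatorname{Sp}^*(Y)$ satisfies
$$h_I(Z_Y+X)-h_I(Z_Y)>\eta L.$$
Allow at most $n$ additions along any path. By (5.4), $h_I(Z_Y)\le4n^2$ always.

By (E1) and (5.6), an addition raises $\Phi$ by at least $\eta L/2$. By Lemma 9(b), $\Phi$ falls by at most $2\ell$ on average before the next addition, or before time $n$ if there is none. Its final mean is at most $2n$, by Lemma 9(a), (5.2) and (5.3). So the expected number of additions is $O(n/(\eta L))$.

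Call $Y\in\mathcal Y_t$ *settled* if it is regular and the limit of $n$ additions has not been reached. Then $Y_t$ is unsettled with probability $O(n^{-0.01})$.

Let $R_t(x)$ be the sum of $\rho(X;\mu_Y)$ over the additions made along $x$ up to time $t$. By (5.6), $\mathbb ER_n\le Cn\delta/\eta$.

Let $\chi(Y)$ be the Holevo quantity of $Z_Y$ for the partition of $Y\in\mathcal Y_t$ by $\mathcal Y_{t+T}$. Put $b_t=\mathbb E[R_t-\rho(Z_{Y_t};\mu_{Y_t})]$. Subadditivity and concavity give
$$0\le b_t\le\mathbb ER_n,\qquad\mathbb E\chi(Y_t)\le b_{t+T}-b_t.$$
Consequently $\sum_t\mathbb E\chi(Y_t)\le CTn\delta/\eta$.

If $Y_t(y)$ is settled, put
$$V_t(y)=\max_{a\in\operatorname{Sp}^*(Y_t(y))}\frac1T\sum_{s=t}^{t+T-1}|\hat\mu_{Y_{s+1}(y)}(a)-\hat\mu_{Y_s(y)}(a)|.$$
Put $V_t(y)=0$ otherwise, or if the set is empty. Lemma 8 applies to each settled cell with $u=\eta L$. By Jensen's inequality,
$$\frac1n\sum_{t\le2n}\mathbb EV_t\le C\Big(\frac{\eta L}T+\frac\delta\eta\Big)^{1/6}\le C\epsilon^2.\tag{5.7}$$

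### Step 4: returning to the original partitions

Let $a(x)$ attain the supremum in (1.2). It exists by the Riemann–Lebesgue lemma, and it does not depend on $i$.

Cover $[0,n]$ by consecutive windows $[t_0,t_1]\subset[0,2n]$ of length $T$. For one window, choose $x\sim\mu$ and then $y\sim\mu_{I_{t_1}(x)}$. Thus $y\sim\mu$ as well. For $t$ in the window, put
$$m_t=\hat\mu_{Y_t(y)}(a(x)),\qquad\Delta_t(x)=\sum_{Y\in\mathcal Y_t}|\mu_{I_{t_1}(x)}(Y)-\mu_{I_t(x)}(Y)|.$$
Then
$$\big|\hat\mu_{I_t(x)}(a(x))-\mathbb E[m_t\mid x]\big|\le\Delta_t(x).\tag{5.8}$$
Let $g_t=\mathbb E\Sigma_t-H(\mathcal Y_t|\mathcal P_t)\in[0,\mathbb E\Sigma_n]$. Pinsker's inequality and (5.3) give
$$\tfrac12\mathbb E\Delta_t^2\le H(\mathcal Y_t|\mathcal P_t)-H(\mathcal Y_t|\mathcal P_{t+T})\le g_{t+T}-g_t.$$
By (5.2), the average of $\mathbb E\Delta_t$ over all windows and times is at most $C(T\,\mathbb E\Sigma_n/n)^{1/2}\le C\epsilon$.

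Call $t$ *bad* if any of the following holds:

1. $Y_t(y)$ is unsettled;
2. $V_t(y)>\epsilon$;
3. $Y_t(y)$ is regular and $a(x)\in\operatorname{Sp}(Y_t(y))\setminus\operatorname{Sp}^*(Y_t(y))$.

Consider the first time in the window, if any, that is not bad and has $|m_t|\ge\epsilon$. From that time to $t_1$, the variation of $m$ is at most $\epsilon T$. Every earlier time is bad or has $|m_t|<\epsilon$. Hence
$$\sum_{t_0\le t<t_1}|m_{t+1}-m_t|\le3\epsilon T+2+4\#\{\text{bad times}\}.\tag{5.9}$$

Events 1 and 2 have average probability $O(\epsilon)$, by Step 3. Given $x$, the probability of event 3 is at most $\Delta_t(x)$ plus the $i$-th term of (5.5), taken with $a=a(x)$ and $I=I_t(x)$.

Combine (5.8) and (5.9), sum over the windows, and average over $1\le i\le i_*$. The left side of (1.2) is at most
$$Cn\Big(\epsilon+\frac1{\delta i_*}\Big)\le C\epsilon n.\qquad∎$$

## 6. Arbitrarily many scales

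For a finite sequence $m=(m_j)$, let $\mathcal J_\eta(m)$ be the largest $k$ for which there are $j_1<j_1'\le j_2<j_2'\le\dots\le j_k<j_k'$ with every $|m_{j'_s}-m_{j_s}|>\eta$.

Let $\mathcal T$ be a finite tree of dyadic intervals with root $[0,1)$, in which each node has zero or two children. Let $Q_0(x)\supset Q_1(x)\supset\cdots$ be the nodes containing $x$. In this section and the next, $\mu=f\,dx$ is a probability measure with
$$f\le e^r,\qquad A^{-1}\le\mu(I)/|I|\le A\quad(I\in\mathcal T).\tag{6.1}$$
We assume $r$ is large, and we now put $\epsilon=(\log r)^{-1/240}$.

**Proposition 10.** We have
$$\int\sup_{\xi\in\mathbb Z}\mathcal J_{30\epsilon}\big((\hat\mu_{Q_j(x)}(\xi))_j\big)\,d\mu(x)\le C\epsilon r.$$

*Proof.* We select about $r\epsilon^{-6}$ nodes on a typical path, in such a way that they detect the jumps of every frequency.

**Lists of frequencies.** For a list $\Lambda=(\xi_1,\dots,\xi_d)$ of integers and $\theta\in\mathbb T^d$, put
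$$k(\theta,y)=\prod_{s\le d}\big(1+\tfrac12\cos2\pi(\theta_s-\xi_sy)\big),$$
$$p_I(\theta)=\int k(\theta,y)\,d\mu_I(y),\qquad q_I(\theta)=\int k(\theta,y)\,d\lambda_I(y).$$
These are probability densities in $\theta$. The quantity $D(p_I\|q_I)+\log(\mu(I)/|I|)$ is at most $r$. By the log-sum inequality, its $\mu$-average does not decrease on passing to the children of $I$.

Start with the empty list. At each node, take the parent's list and append integers as long as doing so raises this quantity by more than $\epsilon^2/200$. The mean final length is at most $200r/\epsilon^2$.

Fix $\xi\in\mathbb Z$ and a node $I$ with its list. For any real interval $K$, put
$$v_K(\theta)=\int_Ke(\xi y)k(\theta,y)\,dy\Big/\int_Kk(\theta,y)\,dy.$$
A new coordinate $\theta'$ associated with $\xi$ would satisfy $\mathbb E[e(\theta')\mid y]=e(\xi y)/4$. The stopping rule, the chain rule for $D$, and Pinsker's inequality therefore give
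$$\Big|\hat\mu_I(\xi)-\int v_Ip_I\Big|\le0.4\epsilon.\tag{6.2}$$

**Recovering a large coefficient.** Let $h$ be the least integer with $2^{-h}\le\epsilon^3/64$. Call $I$ *flat* if $\sum_J|\mu_I(J)-2^{-h}|\le\epsilon/10$, where $J$ runs over its $2^h$ equal dyadic subintervals. Pinsker's inequality and telescoping over generations give
$$\sum_{I\text{ not flat}}\mu(I)\le Chr/\epsilon^2.\tag{6.3}$$

Suppose $I$ is flat and $|\hat\mu_I(\xi)|\ge\epsilon$. We claim that for each of these subintervals $J'$ there is a function $\Gamma$ with $|\Gamma|\le4/\epsilon$ and
$$\Big|e(\xi y)-\int\Gamma(\theta)k(\theta,y)\,d\theta\Big|\le\epsilon\qquad(y\in J').\tag{6.4}$$

Since $k(\theta+s\Lambda,y+s)=k(\theta,y)$, we have
$$\int v_{I+s}(\theta)k(\theta,y)\,d\theta=e(\xi y)\beta(y-s),\qquad\beta(y)=\int v_{I-y}(\theta)k(\theta,0)\,d\theta.$$
Here $|\beta|\le1$. Differentiating the quotient $v_{I-y}$ gives
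$$|\beta'(y)|\le2\sum_{z\in\partial I}\int\frac{k(\theta,z)k(\theta,y)}{\int_Ik(\theta,u)\,du}\,d\theta,\qquad\text{so}\qquad\int_I|\beta'|\le4.$$

By (6.2) and flatness, the mean of $\sup_J|\beta|$ over the subintervals $J$ is at least $\epsilon/2$. So a proportion at least $\epsilon/4$ of them have $\sup_J|\beta|\ge\epsilon/4$. On one of these, $\beta$ has variation at most $16\cdot2^{-h}/\epsilon\le\epsilon^2/4$. Thus $|\beta/\beta_0-1|\le\epsilon$ on that $J$, for some $\beta_0$ with $|\beta_0|\ge\epsilon/4$. If $J'=J+s$, then $\Gamma=v_{I+s}/\beta_0$ satisfies (6.4).

**Selecting the nodes.** Mark the root. Going down the tree, mark $J$ if any of the following holds:

- $J$ is a leaf;
- the list changes at $J$;
- $J$ or its parent is not flat;
- $\|p_J-p_K\|_1>\epsilon^2$, where $K$ is the last marked strict ancestor and both densities use the list of $K$.

The quantity $\int p_J\log p_J$ lies between zero and the length of the list, and appending to the list does not decrease it. From a marked node to the next ones, its mean rises by at least $\epsilon^4/2$ times the probability of a mark of the fourth kind. Together with (6.3), this bounds the mean number of marks on a path by $Cr\epsilon^{-6}$.

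Let $K_0(x)\supset K_1(x)\supset\cdots$ be the marked nodes containing $x$, with the leaf repeated indefinitely. Apply Theorem 5 to successive blocks of $n=\lceil r\epsilon^{-6}\rceil$ marks. The mean number of nontrivial blocks is bounded, so
$$\int\sup_\xi\sum_t|\hat\mu_{K_{t+1}(x)}(\xi)-\hat\mu_{K_t(x)}(\xi)|\,d\mu\le Cr\epsilon^{-6}(\log r)^{-1/30}=C\epsilon^2r.\tag{6.5}$$

Fix $x$ and $\xi$, and put $m_j=\hat\mu_{Q_j(x)}(\xi)$. Let $j_0$ be the first index of a flat node with $|m_j|\ge\epsilon$, or $\infty$ if there is none. A *run* consists of a marked node and the unmarked nodes that follow it on the path.

In a run with more than one node, all nodes are flat and have the same list, and their densities differ by at most $2\epsilon^2$ in $L^1$. Two values $m_j$ in a run therefore differ by at most $2\epsilon$ if both indices are below $j_0$. By (6.4), they differ by at most $10\epsilon$ if both are at least $j_0+h$.

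So the runs meeting $[j_0,j_0+h)$ account for $O(h)$ jumps larger than $30\epsilon$. Every other such jump forces a change of more than $10\epsilon$ between marked nodes. Hence
$$\mathcal J_{30\epsilon}(m)\le Ch+\epsilon^{-1}\sum_t|\hat\mu_{K_{t+1}(x)}(\xi)-\hat\mu_{K_t(x)}(\xi)|,$$
and (6.5) finishes the proof. ∎

## 7. From jumps to a dyadic singular integral

Define
$$M_j^\xi(x)=\int f(y)e(\xi y)\,d\lambda_{Q_j(x)}(y),\qquad T^\xi f=\sum_j\varepsilon_j(M^\xi_{j+1}-M_j^\xi).$$
The martingales are stopped at the leaves. Here $\varepsilon_j$ equals $1$ on the left half, and $-1$ on the right half, of each dyadic interval of length $2^{-j-1}$.

**Lemma 11.** Let $M$ be a finite dyadic martingale on an interval $J$, with $|M|\le A$, and let $0<\eta\le1$. There is a function $R\ge0$ with $\lambda_J\{R>t\}\le C\eta^{-2}e^{-t}$ such that, for all $i<j$,
$$\Big|\sum_{i\le l<j}\varepsilon_l(M_{l+1}-M_l)\Big|\le C\eta(1+R)+C\mathcal J_\eta(M_i,\dots,M_j).$$

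*Proof.* Let $\tau_0$ be the initial time. Let $\tau_{k+1}$ be the first time after $\tau_k$ with $|M-M_{\tau_k}|>\eta$. Orthogonality gives
$$\sum_k\mathbb P(\tau_k<\infty)\le C\eta^{-2}.\tag{7.1}$$
Let $d_l=M_{l+1}-M_l$ if this has modulus at most $2\eta$, and let $d_l=0$ otherwise. The omitted differences contribute at most $2A\mathcal J_\eta$. Only the last step of a stage $[\tau_k,\tau_{k+1}]$ can be omitted.

For conditionally symmetric complex martingale differences $\Delta_l$ and $s>0$, the inequality $\cosh u\le e^{u^2/2}$ and the maximal inequality for supermartingales give
$$\mathbb P\Big(\exists j:\Big|\sum_{l<j}\Delta_l\Big|>s\sum_{l<j}|\Delta_l|^2+t/s\Big)\le4e^{-t}.\tag{7.2}$$

Start at some $\tau_k$ and sum up to $j$. Let $Q=\sum|d_l|^2$, let $\kappa$ be the number of stages begun, and let $\tau(l)$ be the last stopping time not exceeding $l$. Expanding the square of $\sum d_l$ within each stage gives
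$$Q\le9\eta^2\kappa+2\Big|\sum_l\overline{(M_l-M_{\tau(l)})}\,d_l\Big|.$$
Apply (7.2) to the last sum with $s=1/(4\eta^2)$, and to $\sum\varepsilon_ld_l$ with $s=1/\eta$. Outside a set of conditional probability $8e^{-t}$ we obtain, for all $j$,
$$Q\le C\eta^2(\kappa+t),\qquad\Big|\sum\varepsilon_ld_l\Big|\le C\eta(\kappa+t).$$
Sum the exceptional probabilities over $k$ using (7.1). For a range $[i,j]$, start at $\tau(i)$ and note that $\kappa\le\mathcal J_\eta(M_i,\dots,M_j)+2$. ∎

**Proposition 12.** Under (6.1), $\int_0^1\sup_{\xi\in\mathbb R}|T^\xi f|\le C\epsilon r$.

*Proof.* We have
$$|M_l^\xi(x)-e((\xi-\theta)x)M_l^\theta(x)|\le C|\xi-\theta|2^{-l}.\tag{7.3}$$
So we may restrict to integer $\xi$, at a bounded cost.

Put $\eta_k=31A\epsilon2^{-k}$. Since $M_j^\xi=M_j^0\,\hat\mu_{Q_j}(\xi)$,
$$\mathcal J_{\eta_0}(M^\xi)\le\mathcal J_{30\epsilon}\big((\hat\mu_{Q_j}(\xi))_j\big)+\mathcal J_\epsilon(M^0).$$
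The last term has mean $O(\epsilon^{-2})$, by (7.1) with $\eta=\epsilon/2$. Proposition 10 thus gives
$$\int\sup_\xi\mathcal J_{\eta_0}(M^\xi)\le C\epsilon r.\tag{7.4}$$

For each $k\ge0$ we construct a family of pairs $(J,\theta)$. Start with $g=0$ and go down the tree. At $J$, suppose that $\int(f-g)e(\theta y)\,d\lambda_J$ has modulus greater than $\eta_k/2$ for some integer $\theta$. Record $(J,\theta)$ and add $c\,e(-\theta y)1_J$ to $g$, where $c$ has modulus $\eta_k/2$ and the argument of that integral. Repeat until no such $\theta$ remains.

Each addition lowers $\|f-g\|_2^2$ by at least $|J|\eta_k^2/4$. Hence $\sum|J|\le4e^r\eta_k^{-2}$.

Let $N_k(x)$ count the recorded pairs with $x\in J$, with multiplicity. If $|M_j^\xi(x)|>\eta_k$, then after $Q_j(x)$ has been processed the corresponding coefficient of $g$ exceeds $\eta_k/2$. Since $|\hat\lambda_I(u)|\le1/(|u||I|)$, some recorded pair satisfies
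$$J\supset Q_j(x),\qquad|\xi-\theta|2^{-j}\le N_k(x).\tag{7.5}$$

For each recorded pair, apply Lemma 11 to $M^\theta$ on $J$ with $\eta=5\eta_k$. Let $R_k(x)$ be the maximum of $\log(e+N_k(x)/\eta_k)$ and the resulting functions $R(x)$. Then $|\{R_k>t\}|\le Ce^r\eta_k^{-4}e^{-t}$, so $\int R_k\le C(r+k)$.

Fix $x$ and $\xi$. Let $j_k$ be the first $j$ with $|M_j^\xi(x)|>\eta_k$, or $\infty$ if there is none. Put $j_{-1}=\infty$. The ranges $B_k=[j_k,j_{k-1})$ partition the times from the first nonzero value onward. For $k\ge1$ we have $|M^\xi|\le2\eta_k$ on $B_k$. The step entering $B_k$ has size at most $2|M^\xi_{j_k}|$, so these steps contribute $O(1)$ in total.

Let $\mathcal J^{(k)}$ be the count $\mathcal J_{4\eta_k}$ for $M^\xi$ on $B_k$. It vanishes for $k\ge1$, and $\mathcal J^{(0)}\le\mathcal J_{\eta_0}(M^\xi)$.

If $B_k$ is nonempty, choose $\theta$ by (7.5) at $j=j_k$. The first $CR_k$ steps of $B_k$ contribute $O(\eta_kR_k+\mathcal J^{(k)})$. On the rest of $B_k$, the errors (7.3) sum to at most $\eta_k$. So $\mathcal J_{5\eta_k}(M^\theta)\le\mathcal J^{(k)}$ there, and Lemma 11 gives the same bound. Altogether,
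$$|T^\xi f(x)|\le C\Big(1+\mathcal J_{\eta_0}(M^\xi(x))+\sum_k\eta_kR_k(x)\Big).$$
Take the supremum over $\xi$, integrate, and use (7.4). ∎

## 8. Fourier series

Let $h$ and $k$ take the values $(1,1,-1,-1)$ and $(1,-1,-1,1)$ on the four quarters of $[0,1)$, and vanish elsewhere. The first term of $T^0$ has kernel $k(x)h(y)$. Its average over translations is $\phi(x-y)$, where $\phi(u)=\int k(y+u)h(y)\,dy$. This function is odd, bounded and supported in $[-1,1]$, and $\int_0^\infty\phi=-1/8$. Therefore
$$K_N(u):=\int_{2^{-N}}^1\phi(u/s)\frac{ds}{s^2}=-\frac1{8u}+O(1)\qquad(2^{-N}\le|u|\le1).$$
Also $K_N=O(2^N)$ everywhere.

For $m\le2^N$, the Dirichlet kernel restricted to $[-\frac12,\frac12]$ thus differs from $-\frac8\pi\sin(2\pi mu)K_N(u)$ by $O(1_{|u|\le1}+2^N1_{|u|\le2^{-N}})$. Let $T^\xi_{s,t}$ be the first $N$ terms of the operator of Section 7, for the dyadic grid translated by $t$ and then dilated by $s$. Let $\mathcal M$ be the uncentered maximal function. Then
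$$\max_{m\le2^N}|S_mf|\le C\mathcal Mf+C\int_{1/2}^1\int_0^1\sup_{\xi\in\mathbb R}|T^\xi_{s,t}f|\,dt\,ds.\tag{8.1}$$

Suppose $f\ge1$, and fix $B\ge1$. In each grid, take the top intervals on which $f$ has average at most $B$. Subdivide an interval whenever its generation is below $N$ and its average is at most $B$. After rescaling and normalizing, these trees satisfy (6.1) with $A=2B$, provided $\|f\|_\infty\le e^r$. On $\{\mathcal Mf\le B\}$, the tree operators coincide with $T^\xi_{s,t}f$ up to this normalization.

**Proof of Theorem 3.** We may assume $r$ is large. If $f\ge0$, apply (8.1) and Proposition 12 to $1+f$ and let $N\to\infty$. This gives
$$\int_{\{\mathcal M(1+f)\le B\}}S^*f\le C_B\Psi(r).$$
Take $B$ large, and split a complex $f$ into four nonnegative parts. We obtain an absolute constant $K$ such that
$$|\{S^*f>K\Psi(r)\}|\le1/10\quad\text{whenever }\|f\|_1\le1,\ \|f\|_\infty\le e^r.\tag{8.2}$$

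Let $E=\{S^*f>\lambda\}$ have positive measure, and put $k=\lceil1/|E|\rceil$. Let $g=k^{-1}\sum_{i\le k}\pm f(\cdot-t_i)$, with independent uniform signs and translations. A given point lies in some $E+t_i$ with probability at least $1/2$. In that case $S^*g>\lambda/k$ there with conditional probability at least $1/2$, as one sees by flipping one sign.

So some $g$ has $|\{S^*g>\lambda/k\}|\ge1/4$. Since (8.2) applies to $g$, we get $\lambda\le kK\Psi(r)$. Thus $\lambda|E|\le2K\Psi(r)$. ∎

We will use the log-convexity of weak $L^1$ [Ka]:
$$\Big\|\sum_{k\ge0}g_k\Big\|_{1,\infty}\le C\sum_{k\ge0}\log(k+2)\|g_k\|_{1,\infty}.\tag{8.3}$$

**Proof of Theorem 1.** For $k\ge1$, let $f_k$ be $f$ restricted to $\{e^{2^k}<|f|\le e^{2^{k+1}}\}$, and put $a_k=\|f_k\|_1+4^{-k}$. Apply Theorem 3 to $f_k/a_k$ with $r=2^{k+2}$. It gives
$$\|S^*f_k\|_{1,\infty}\le Ca_k2^kk^{-1/240}.$$
The hypothesis implies $\sum a_k2^kk^{-1/250}<\infty$. By (8.3), $\|S^*(\sum_{k\ge K}f_k)\|_{1,\infty}\to0$ as $K\to\infty$. The rest of $f$ is bounded, so its Fourier series converges a.e. by Carleson's theorem. Hence $\limsup_m|S_mf-f|=0$ a.e. ∎

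**Proof of Theorem 2.** By linearity we may assume $f\ge1$. Let $F_M$ be the Fejér kernel with coefficients $(1-|j|/M)_+$. For $m\le2^N$,
$$S_mf=S_m(2F_{2^{N+1}}*f-F_{2^N}*f).$$
For large $N$, each of the two Fejér means $g$ satisfies $1\le g\le e^N$ and $\mathcal Mg\le C\mathcal Mf$. Form the trees above for $g$, with threshold $CB$, and let $\mu$ be the normalized measure $g\,dx$ on one of them. Put
$$V(x)=\sup_{\xi\in\mathbb Z}\sum_j|\hat\mu_{Q_{j+1}(x)}(\xi)-\hat\mu_{Q_j(x)}(\xi)|.$$

By Theorem 5, the same quantity started at any node has conditional mean at most $b=C_BN(\log N)^{-1/30}$. Restart it each time it exceeds $2b$. Each further restart has conditional probability at most $1/2$, and each stage contributes at most $2b+2$. So $\|V\|_p\le C_pb$ for all $p<\infty$.

For integer $\xi$ we have $|T^\xi g|\le C_B(V+\sum_j|M^0_{j+1}-M_j^0|)$. By Cauchy–Schwarz and the martingale square function inequality, the last sum has $L^p$ norm $O_{B,p}(\sqrt N)$. Now (7.3) and (8.1) give
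$$\Big\|\max_{m\le2^N}|S_mf|\Big\|_{L^p(\{\mathcal Mf\le B\})}\le C_{B,p}N(\log N)^{-1/30}.$$

Choose $c<c'<1/30$ and $p$ with $p(1/30-c')>1$. Apply Chebyshev's inequality and the Borel–Cantelli lemma along $N=2^k$. We get $S_mf=O(\log m/(\log\log m)^{c'})$ a.e. on $\{\mathcal Mf\le B\}$. Let $B\to\infty$. ∎

**Proof of Corollary 4.** Let $1<p\le2$ and $\|f\|_{L^p(\mathbb T)}\le1$. Split $f$ at the heights $e^{kp'}$, $k\ge1$. The pieces $f_k$, $k\ge0$, satisfy $\|f_k\|_1\le e^{-k}$ and $\|f_k\|_\infty\le e^{(k+1)p'}$. Theorem 3 and (8.3) give $\|S^*f\|_{1,\infty}\le C\Psi(p')$.

Repeat the random translation argument with normalization $k^{-1/p}$. Now $\mathbb E\|g\|_p^p\le1$, so some $g$ has $\|g\|_p\le10$ and $|\{S^*g>\lambda k^{-1/p}\}|\ge1/10$. It follows that $\|S^*f\|_{p,\infty}\le C\Psi(p')$.

To pass to $\mathbb R$, take $f$ with smooth compactly supported Fourier transform. By modulation we may assume that its spectrum is positive. Apply the periodic bound to $\sum_jf(R(x+j))$ and rescale. The partial sums become Riemann sums for the partial Fourier integrals of $f$. Letting $R\to\infty$ and using Fatou's lemma and density gives the weak bound in (a).

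Theorem 1.1 of [DL] states that a weak-$L^p$ bound $\psi(p')$ for $1<p\le2$, with $\psi$ nondecreasing, implies for all $1<p<\infty$
$$\|\mathcal C\|_{L^p(w)}\le Cpp'\psi(3p')[w]_{A_1},$$
$$\|\mathcal C\|_{L^p(w)}\le C_p\,\psi\big(C_p[w]_{A_p}^{1/(p-1)}\big)[w]_{A_p}^{\max(1,1/(p-1))}.$$
Taking $\psi=\Psi$ gives the rest of (a), and (b).

For (c), put
$$\psi(N)=1+\sum_{1\le m<N}m^{-1}(\log\log(m+20))^{-1/240}\asymp\Psi(\log(N+2)).$$
The Fejér identity above and Theorem 3 give $\|\max_{m\le N}|S_mf|\|_{1,\infty}\le C\psi(N)\|f\|_1$. The sequence $m(\psi(m+1)-\psi(m))$ is nonincreasing. By [M, Theorem 1], these two facts imply a.e. convergence whenever $\sum(\psi(m+1)-\psi(m))\,\omega(f,1/m)_1<\infty$. ∎
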